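\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\title{The volume spectrum of flat tori, Klein bottles and reflection polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute every $p$-width of every compact flat two-dimensional orbifold. For a torus $\R^2/\Lambda$, the $p$-width is half the least perimeter of a convex set that is symmetric about the origin and contains at least $p+1$ points of $\Lambda$. The same formula, with a different way of counting lattice points, holds for Klein bottles, rectangles, the equilateral triangle and all other quotients of the plane by wallpaper groups. The proof attaches to each member of a sweepout a lattice polygon of periods, and to each vertex of this polygon a multi-valued phase. Lifting the phases to a cover allows them to be assembled into a trigonometric polynomial. As an application we obtain a two-term Weyl law for these surfaces, with a remainder of order exactly $p^{-1/6}$.
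\end{abstract}

\section{Introduction}\label{sec:intro}

In this paper we determine the volume spectrum of the compact flat orbifolds $M=\R^2/\Gamma$, where $\Gamma$ is a discrete cocompact group of isometries. Among them are the flat tori and Klein bottles, the flat cylinders and M\"obius bands with geodesic boundary, the rectangles, and the three triangles that tile the plane by reflection. The volume spectrum, introduced by Gromov~\cite{Gromov}, is a sequence $\omega_1\le\omega_2\le\dots$ of min-max values for the length of curves, called the $p$-widths. It is a nonlinear counterpart of the spectrum of the Laplacian. Upper bounds come from explicit families of curves, such as nodal sets~\cite{Guth,BBH}. A lower bound has to account for all families, and this is where the difficulty lies.

Liokumovich, Marques and Neves~\cite{LMN} proved that on a compact surface $\omega_p$ is asymptotic to a universal constant times $\sqrt{\abs{M}p}$, where $\abs{M}$ is the area. Chodosh and Mantoulidis~\cite{CM} showed that the widths of the round sphere are $2\pi\lfloor\sqrt p\rfloor$, extending the low widths found by Aiex~\cite{Aiex}, and so identified the constant as $\sqrt\pi$. Marx-Kuo~\cite{MK} treated the round projective plane. These computations rest on the fact that all closed geodesics of the surface have the same length, which leaves few possible values for a width. A flat surface has geodesics of many lengths, and far less has been known. Chodosh and Cholsaipant~\cite{CC} computed the first four widths of the equilateral triangle and the first three of the square. To our knowledge the full spectrum has not been found for any flat surface.

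Part of our proof resembles Carberry and Ogilvie's description of the equivariant harmonic tori in the $3$-sphere~\cite{CO}. They sort spectral curves by their periods and closing conditions, one of which is expressed by a function that is only defined up to periods. They lift this function to a cover on which it is single-valued, compute how it is shifted by the covering transformation that exchanges the labels of two branch points, and then descend to the moduli space. Similar steps appear here for curves on a torus. The two labels are now the two sides of a curve, the periods are those of an integer-valued height function, and the multi-valued function is the mean height. Our objects are combinatorial, and no spectral curves are needed.

The simplest example shows what is involved. The set where $\cos(2\pi\ip{\kappa}{z}+\pi\tau)$ is positive is a union of parallel strips. From this set one can read off the frequency $\kappa$, up to sign, and then the phase $\tau$ modulo $2$. Adding $1$ to $\tau$ exchanges the set with its complement. We show that a general set has a whole polygon of frequencies, that each vertex of the polygon has a phase with the same behaviour, and that the perimeter of the polygon is controlled by the length of the boundary of the set. A Borsuk--Ulam argument then forces some member of any sweepout to have a large polygon.

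Our results are as follows. Let $\Lambda^*$ be the dual of the translation lattice $\Lambda$ of $\Gamma$. For a compact convex set $P=-P$, let $V(P)$ be the space of real $\Gamma$-invariant trigonometric polynomials with frequencies in $P\cap\Lambda^*$. {\bf Theorem~\ref{thm:widths}} states that for every $p\geq1$
\[
\omega_p(M)=\frac{\abs{M}}{2}\min\left\{\Per P \;\middle|\; \dim V(P)\ge p+1\right\}.
\]
Here the perimeter of a segment is twice its length. For a torus this reads
\begin{equation}\label{eqn:torus}
\omega_p(\R^2/\Lambda)=\frac12\min\left\{\Per P\;\middle|\; P=-P\text{ convex},\ \#(P\cap\Lambda)\ge p+1\right\}.
\end{equation}
In {\bf Theorem~\ref{thm:weyl}} we deduce that there are constants $0<c<C$, depending on $M$, such that for all large $p$
\[
\omega_p(M)=\sqrt{\pi\abs{M}p}-\frac{\abs{\partial M}}{4}-e_p,
\qquad c\,p^{-1/6}\le e_p\le C\,p^{-1/6}.
\]
Thus on these surfaces the volume spectrum detects the length $\abs{\partial M}$ of the boundary, as the Laplace spectrum does. Together with~\cite{LMN}, this also gives a derivation of the constant $\sqrt\pi$ that uses neither phase transitions nor the regularity theory of min-max geodesics.

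Several ingredients have a history of their own. The polygon of frequencies is the dual unit ball of an intersection norm, and the integrality of its vertices is of the kind established by Schrijver~\cite{Schrijver} and by Cossarini and Dehornoy~\cite{CD}. Height functions go back to Thurston~\cite{Thurston}. The idea of attaching an amplitude and a phase to each lattice point of a polygon was suggested by Kenyon and Okounkov's coordinates for periodic dimer models~\cite{KO}. Lemma~\ref{lem:localise} is a version of the discretisation of Marques and Neves~\cite{MN17} and of the localised families of Guth and Liokumovich~\cite{GL}. The exponent in the remainder is the one that Balog and B\'ar\'any~\cite{BB} and B\'ar\'any and Larman~\cite{BL} found for the convex hull of the lattice points in a disc. We prove the statements that we need in each case.

Two questions are left open. The first is whether the term $-\abs{\partial M}/4$ appears for a general surface with boundary, under some hypothesis on its periodic billiard trajectories. The second is whether the method extends to hyperbolic surfaces or to tori of higher dimension. The obstacle is that our phases exist because any two loops in independent homology classes must meet, and this is special to the $2$-torus.

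The paper is arranged as follows. Section~\ref{sec:trig} treats nodal sets of trigonometric polynomials. It gives the upper bound and serves as a model for what follows. Section~\ref{sec:general} proves the lower bound for arbitrary sweepouts and ends with Theorem~\ref{thm:widths}. Section~\ref{sec:cor} specialises the formula to tori and rectangles and proves the two-term Weyl law.

It remains to recall the definition of the widths. Put $T=\R^2/\Lambda$ and $G=\Gamma/\Lambda$, so that $M=T/G$ and $\abs{T}=\abs{G}\abs{M}$. The boundary $\partial M$ is the image of the mirrors of $\Gamma$. Let $\mathcal C$ be the space of $G$-invariant subsets of $T$ of finite perimeter, modulo null sets, with the area $\abs{A\sd B}$ of the symmetric difference as distance. A null-homologous mod $2$ cycle in $M$, relative to $\partial M$, is an unordered pair $\{A,T\setminus A\}$ in $\mathcal C$, and its length is $\Per(A)/\abs{G}$.

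Let $X$ be a finite simplicial complex with a free simplicial involution $x\mapsto -x$, and let $w\in H^1(X/\pm;\Z_2)$ be the class of this double cover. A continuous map $\Omega:X\to\mathcal C$ is \emph{odd} if $\Omega(-x)=T\setminus\Omega(x)$. It is a \emph{$p$-sweepout} if in addition $w^p\neq0$, and the perimeter of $\Omega(x)$ inside any disc of radius $r$ tends to zero with $r$, uniformly in $x$ and the disc. Then
\[
\omega_p(M)=\frac1{\abs{G}}\,\inf_{\Omega}\,\sup_{x\in X}\Per\Omega(x),
\]
the infimum being over all $p$-sweepouts. This is the usual definition~\cite{LMN,MN17}, written on the double cover of the space of cycles~\cite{MN21}. For the lower bound we use only the following consequence of the condition $w^p\ne0$.

\begin{lem}[Borsuk--Ulam]\label{lem:BU}
If $w^p\neq0$ then there is no continuous odd map from $X$ to $\R^p\setminus\{0\}$.
\end{lem}

Indeed, such a map would exhibit $w$ as the pullback of a class on $\R\mathrm{P}^{p-1}$.

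\section{Sweepouts by Trigonometric Polynomials}\label{sec:trig}

This section constructs the sweepouts that will turn out to be optimal. The method, which combines nodal sets with Crofton's formula, is that of Gromov and Guth~\cite{Gromov,Guth}. We go through it because the same formula will be used in the opposite direction in Section~\ref{sec:general}.

Let $\Lambda^*=\{\kappa \mid \ip{\kappa}{\Lambda}\subset\Z\}$. It is obtained from $\Lambda$ by rotating through a right angle and dividing by $\abs{T}$. By a \emph{body} we mean a non-empty compact convex set $P\subset\R^2$ with $P=-P$; it may be a segment or a point. Its support function is $H_P(v)=\max_{\kappa\in P}\ip{\kappa}{v}$, and its perimeter is
\[
\Per P=\int_0^{2\pi}H_P(e^{i\theta})\,d\theta .
\]
The space $V(P)$ consists of the real $\Gamma$-invariant functions
\[
F(z)=\sum_{\kappa\in P\cap\Lambda^*}a_\kappa\, e^{2\pi i\ip{\kappa}{z}}.
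\]
The set of frequencies of such a function is invariant under the linear parts of the elements of $\Gamma$, which we call the point group. We may therefore intersect $P$ with its images under the point group, and then pass to the convex hull of the lattice points that remain. This does not change $V(P)$ or increase the perimeter. There are finitely many lattice polygons $P=-P$ of bounded perimeter, so
\[
L_p:=\min\left\{\Per P\;\middle|\;\dim V(P)\ge p+1\right\}
\]
is attained, and by a lattice polygon invariant under the point group.

Suppose that $S\subset T$ is a finite union of arcs, with length $\abs{S}$ and unit normal $\nu$. Define $Z_S(v)=\int_S\abs{\ip{\nu}{v}}$. This function of $v$ is Lipschitz with constant $\abs{S}$, and
\begin{equation}\label{eqn:Z}
\int_0^{2\pi}Z_S(e^{i\theta})\,d\theta=4\abs{S}.
\end{equation}
For a primitive vector $\gamma\in\Lambda$, the closed geodesics $\beta$ with period $\gamma$ are parametrised by a circle of length $\abs{T}/\abs{\gamma}$, measured orthogonally to $\gamma$. Projecting $S$ to this circle gives Crofton's formula
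\begin{equation}\label{eqn:crofton}
\int \#(S\cap\beta)\,d\beta=\frac{Z_S(\gamma)}{\abs{\gamma}}.
\end{equation}

\begin{lem}\label{lem:upper}
For every $p\geq 1$ we have $\omega_p(M)\le\frac12\abs{M}L_p$.
\end{lem}

\begin{proof}
Choose $P$ attaining $L_p$, and let $X$ be the unit sphere of $V(P)$. For $F\in X$ put $\Omega(F)=\{F>0\}$. The zero set $S$ of $F$ is a finite union of arcs and points. It has measure zero, so $\Omega$ is continuous and odd. Also $w^p\ne0$, because $X/\pm$ is a projective space of dimension at least $p$.

The restriction of $F$ to a closed geodesic of primitive period $\gamma$ is a trigonometric polynomial of degree at most $H_P(\gamma)$. For almost every such geodesic it is not identically zero, and so has at most $2H_P(\gamma)$ zeroes. By~\eqref{eqn:crofton},
\[
Z_S(\gamma)\le2\abs{T}H_P(\gamma).
\]
The directions of primitive vectors are dense, so this holds for all vectors. Integrating with~\eqref{eqn:Z} gives $\abs{S}\le\frac12\abs{T}\Per P$.

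The geodesics of period $\gamma$ that meet a disc $D$ of radius $r$ have measure at most $2r$. Hence $Z_{S\cap D}(\gamma)\le4r\abs{\gamma}H_P(\gamma)$. Applied to a basis of $\Lambda$, this bounds the length of $S\cap D$ by a fixed multiple of $r$. Thus $\Omega$ is a $p$-sweepout, and dividing its maximal perimeter by $\abs{G}$ gives the result.
\end{proof}

When $M=T$ the longest members of this family are easy to write down. A lattice polygon $P=-P$ is a sum of segments $[-v_j/2,v_j/2]$, where the $v_j\in\Lambda^*$ are its edges, one from each opposite pair. The product $\prod_j\cos(\pi\ip{v_j}{z}+\theta_j)$ lies in $V(P)$. For generic $\theta_j$ it vanishes on a union of closed geodesics of total length $\abs{T}\sum\abs{v_j}=\frac12\abs{T}\Per P$.

Finally, consider how one might recover the single wave $\cos(2\pi\ip{\kappa}{z}+\pi\tau)$ from its signs. Let $h(z)$ be the integer nearest to $2\ip{\kappa}{z}+\tau$. It is even where the wave is positive and odd where the wave is negative. It increases by one at each change of sign along a line in the direction of $\kappa$, and it satisfies $h(z+\gamma)=h(z)+2\ip{\kappa}{\gamma}$. These properties determine $h$ up to an even constant, and $\tau$ is the mean value of $h(z)-2\ip{\kappa}{z}$. This description of $\tau$ does not mention the wave, and it is the one that we shall generalise.

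\section{Arbitrary Sweepouts}\label{sec:general}

Our aim in this section is to show that no sweepout does better than those just constructed. We do so by converting any sweepout into a family of non-zero trigonometric polynomials.

The argument has four stages. In Part~\ref{sub:polygon} we consider colourings of a triangulation of $T$ in which some triangles may be left blank. To each we attach a polygon $K(c)$ of periods. Lemma~\ref{lem:height} shows that its vertices lie in $\Lambda^*$, and that each vertex has a height function, unique up to an even constant. The mean height is therefore defined only modulo $2$. In Part~\ref{sub:phase} we pass to the cover on which it is single-valued. There it can be averaged over nested colourings, and we compute how it is shifted by the covering transformations. Descending gives the odd family of polynomials in Lemma~\ref{lem:odd}. In Part~\ref{sub:localise} we approximate a sweepout by colourings whose blank triangles are confined to a few small squares. In Part~\ref{sub:widths} we bound the perimeter of the resulting polygons and apply Lemma~\ref{lem:BU}.

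\subsection{The Polygon of Periods}\label{sub:polygon}

Fix a $G$-invariant triangulation $\mathcal T$ of $T$ with straight edges, and lift it to $\R^2$. A \emph{colouring} $c$ assigns to each triangle of $\mathcal T$ either a sign $\pm1$ or the value $0$, in which case the triangle is \emph{blank}. We say that $c'$ \emph{extends} $c$ if the two agree on every triangle that is not blank for $c$.

A \emph{walk} is a finite sequence of non-blank triangles in $\R^2$, each sharing an edge with the next. Its \emph{cost} is its number of changes of sign. It is \emph{closed}, with \emph{period} $\gamma\in\Lambda$, if its last triangle is the translate of its first by $\gamma$. Define
\[
K(c):=\left\{\kappa\in\R^2\;\middle|\;2\ip{\kappa}{\gamma}\le\operatorname{cost}(W)\text{ for each closed walk $W$ of period }\gamma\right\}.
\]
A closed walk projects to a circuit in a finite graph on $T$. This circuit splits into simple circuits, and both periods and costs add. Hence $K(c)$ is an intersection of finitely many half-planes. It contains $0$, and it is symmetric because walks may be reversed. If $c'$ extends $c$ then $K(c')\subset K(c)$.

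We call $c$ \emph{admissible} if $K(c)$ is bounded. In that case $K(c)$ is a polygon, a segment or a point, and we refer to its extreme points as vertices.

Let $\kappa$ be a vertex. A closed walk $W$ is \emph{tight} if its period $\gamma$ is non-zero and $2\ip{\kappa}{\gamma}=\operatorname{cost}(W)$. The \emph{core} $C(c,\kappa)$ is the set of triangles of $\R^2$ that belong to some tight walk. It is invariant under $\Lambda$. A \emph{height function} for $(c,\kappa)$ is a map $h:C(c,\kappa)\to\Z$ such that $c=(-1)^h$, and such that along every tight walk $h$ increases by one at each change of sign and is otherwise constant.

\begin{lem}\label{lem:height}
Let $c$ be admissible and let $\kappa$ be a vertex of $K(c)$. Then $\kappa\in\Lambda^*$. Height functions for $(c,\kappa)$ exist, any two differ by an even constant, and they satisfy
\begin{equation}\label{eqn:periods}
h(\Delta+\gamma)=h(\Delta)+2\ip{\kappa}{\gamma}\qquad\text{for all }\gamma\in\Lambda.
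\end{equation}
If $c'$ extends $c$ and $\kappa$ is also a vertex of $K(c')$, then $C(c,\kappa)\subset C(c',\kappa)$ and restriction is a bijection between the two sets of height functions.
\end{lem}

\begin{proof}
Since $\kappa$ is an extreme point, there are two tight walks $W_1$, $W_2$ with linearly independent periods. Repeat a tight walk periodically in both directions, and join the barycentres of successive triangles through the midpoint of their common edge. The result is a path in the plane at bounded distance from a line. Two such paths with independent periods must intersect, and therefore pass through a common triangle. The period of any tight walk is independent of that of $W_1$ or that of $W_2$. It follows that any two triangles of the core are joined by a sequence of steps of tight walks, taken forwards or backwards. The difference of two height functions is unchanged by such a step, so it is constant, and it is even because $c=(-1)^h$.

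For existence, fix $\Delta_0$ in the core. Let $d(\Delta,\Delta')$ be the least cost of a walk from $\Delta$ to $\Delta'$, which is finite on the core. Put
\[
h_0(\Delta)=\inf_{\gamma\in\Lambda}\Big(d(\Delta_0+\gamma,\Delta)+2\ip{\kappa}{\gamma}\Big).
\]
A walk from $\Delta_0+\gamma$ to $\Delta_0$ is closed with period $-\gamma$, so $h_0(\Delta_0)=0$ by the definition of $K(c)$. By the triangle inequality $h_0$ is finite, and its increment over a step is at most the cost of that step. It satisfies~\eqref{eqn:periods} by construction. Along a tight walk the increments therefore add up to the total cost, so each increment equals the cost of its step. Since the core is connected by such steps, $h_0$ takes integer values, and either $h_0$ or $h_0+1$ is a height function. The triangles $\Delta_0$ and $\Delta_0+\gamma$ have the same sign, so $2\ip{\kappa}{\gamma}=h_0(\Delta_0+\gamma)$ is even. This shows that $\kappa\in\Lambda^*$.

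For the last statement, a walk that is tight for $c$ is tight for $c'$. Hence a height function for $c'$ restricts to one for $c$. Restriction commutes with adding even constants, so it is a bijection.
\end{proof}

\subsection{Lifting the Phase}\label{sub:phase}

Write $b(\Delta)$ for the barycentre of a triangle. By~\eqref{eqn:periods}, the quantity $h(\Delta)-2\ip{\kappa}{b(\Delta)}$ depends only on $\Delta$ modulo $\Lambda$. We define the \emph{phase} $\tau(c,\kappa,h)$ to be its average over the finite set $C(c,\kappa)/\Lambda$.

As a function of the pair $(c,\kappa)$ the phase is multi-valued. It is single-valued on the set of triples $(c,\kappa,h)$, which we regard as a cover of the set of pairs. If we also forget which colour is which, the covering transformations are generated by
\[
\tilde\lambda:(c,\kappa,h)\mapsto(-c,\kappa,h+1).
\]
Its square adds $2$ to $h$ and fixes $(c,\kappa)$. The next lemma plays the part of the shift formula for the closing function in~\cite{CO}.

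\begin{lem}\label{lem:shift}
The phase satisfies
\begin{enumerate}[label=(\roman*)]
\item $\tau\circ\tilde\lambda=\tau+1$;
\item $\tau(c,-\kappa,-h)=-\tau(c,\kappa,h)$;
\item if $c$ is $G$-invariant and $g(z)=Az+a$ belongs to $\Gamma$, then $A^{T}\kappa$ is a vertex of $K(c)$ and $\tau(c,A^{T}\kappa,h\circ g)=\tau(c,\kappa,h)+2\ip{\kappa}{a}$.
\end{enumerate}
\end{lem}

\begin{proof}
The colourings $c$ and $-c$ have the same walks with the same costs, which gives (i). The tight walks for $-\kappa$ are the reverses of those for $\kappa$, which gives (ii). In (iii), the map $g$ preserves costs and multiplies periods by $A$. Hence $A^T$ preserves $K(c)$, and $g$ carries the tight walks for $A^T\kappa$ to those for $\kappa$. So $h\circ g$ is a height function for $(c,A^T\kappa)$. It remains to average the identity $\ip{A^T\kappa}{b(\Delta)}=\ip{\kappa}{b(g\Delta)}-\ip{\kappa}{a}$.
\end{proof}

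To obtain something that varies continuously, we allow the triangles to take intermediate values. Given $f\in[-1,1]^{\mathcal T}$ and $s\in(0,1)$, let $c_{f,s}$ be the colouring that equals the sign of $f$ where $\abs{f}>s$ and is blank elsewhere. As $s$ varies these form a finite chain under extension. All of them extend the colouring $c_f$ that equals $f$ where $\abs f=1$ and is blank elsewhere. Let $\mathcal F$ be the set of $G$-invariant $f$ for which $c_f$ is admissible.

\begin{lem}\label{lem:odd}
There is a continuous map $f\mapsto F_f$, from $\mathcal F$ to a finite-dimensional space of trigonometric polynomials, such that
\[
F_f\neq0,\qquad F_{-f}=-F_f,\qquad F_f\in V(K(c_f)).
\]
\end{lem}

\begin{proof}
For $\kappa\in\Lambda^*$, let $I(f,\kappa)$ be the set of $s\in(0,1)$ such that $\kappa$ is a vertex of $K(c_{f,s})$. Suppose that its measure $\abs{I(f,\kappa)}$ is positive. The colourings $c_{f,s}$ with $s\in I(f,\kappa)$ form a chain. By Lemma~\ref{lem:height}, a height function for any one of them determines height functions $h_s$ for all of them, compatible under restriction. We may therefore average on the cover, setting
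\[
\tilde\tau(f,\kappa)=\frac1{\abs{I(f,\kappa)}}\int_{I(f,\kappa)}\tau(c_{f,s},\kappa,h_s)\,ds .
\]
A different initial choice adds the same even integer to every $h_s$. Hence
\[
a_\kappa(f):=\abs{I(f,\kappa)}\,e^{i\pi\tilde\tau(f,\kappa)}
\]
is well defined. If $\abs{I(f,\kappa)}=0$ we put $a_\kappa(f)=0$. Define
\[
F_f(z)=\sum_{\kappa\in\Lambda^*}a_\kappa(f)\,e^{2\pi i\ip{\kappa}{z}} .
\]
There are finitely many colourings, so only finitely many $\kappa$ occur as $f$ varies.

Every $K(c_{f,s})$ has a vertex, which lies in $\Lambda^*$. Thus $\sum_\kappa\abs{a_\kappa(f)}\ge1$ and $F_f\neq0$. The frequencies of $F_f$ lie in $K(c_f)$, because $K(c_{f,s})\subset K(c_f)$. The three parts of Lemma~\ref{lem:shift} give
\[
a_\kappa(-f)=-a_\kappa(f),\qquad a_{-\kappa}(f)=\overline{a_\kappa(f)},\qquad a_{A^T\kappa}(f)=e^{2\pi i\ip{\kappa}{a}}a_\kappa(f).
\]
These say respectively that $F_f$ is odd in $f$, real, and $\Gamma$-invariant.

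It remains to prove continuity. If $\max\abs{f-f'}\le\delta$, then $c_{f,s}=c_{f',s}$ for all $s$ outside a set of measure at most $\delta\cdot\#\mathcal T$. So $\abs{I(f,\kappa)}$ is continuous in $f$, and $a_\kappa$ is continuous wherever it vanishes.

Suppose instead that $a_\kappa(f)\ne0$. Choose a colouring $c_0$ that equals $c_{f,s}$ for a set of $s\in I(f,\kappa)$ of positive measure, and a height function $h_0$ for $(c_0,\kappa)$. Consider an admissible colouring $c$ that extends $c_0$ or is extended by it, and for which $\kappa$ is a vertex of $K(c)$. It has exactly one height function compatible with $h_0$; denote the corresponding phase by $t(c)$. For $f'$ near $f$ the colouring $c_0$ still occurs among the $c_{f',s}$. Hence $\tilde\tau(f',\kappa)$ may be computed as the average of $t(c_{f',s})$ over $I(f',\kappa)$. The function $t$ takes finitely many values, so this average converges to the one for $f$ as $f'\to f$.
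\end{proof}

\subsection{Localising a Sweepout}\label{sub:localise}

We now have to produce elements of $\mathcal F$ from a sweepout. The blank triangles must be so confined that most closed geodesics of a given period avoid them, and the perimeter must increase only slightly.

We call a set \emph{polygonal} if it is a finite union of polygons. Every $\Omega\in\mathcal C$ is a limit of $G$-invariant polygonal sets whose perimeters have upper limit at most $\Per\Omega$. To see this, mollify the indicator function of $\Omega$ with a radial kernel, approximate the result in $W^{1,1}$ by an invariant piecewise linear function, and choose a superlevel set by the coarea formula.

For polygonal sets $A$, $B$ and $R$, let $A*_RB=(A\cap R)\cup(B\setminus R)$. If $\partial R$ meets $\partial A\cup\partial B$ in finitely many points, then
\begin{equation}\label{eqn:swap}
\Per(A*_RB)+\Per(B*_RA)=\Per A+\Per B+2\abs{\partial R\cap(A\sd B)},
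\end{equation}
where the last term is a length.

\begin{lem}\label{lem:localise}
Let $\Omega:X\to\mathcal C$ be continuous and odd, with $\Per\Omega(x)\le\ell$ for all $x$, and let $\eps>0$. There is a $G$-invariant triangulation $\mathcal T$ of $T$ and a continuous map $x\mapsto f_x\in[-1,1]^{\mathcal T}$, with $f_x$ invariant under $G$ and $f_{-x}=-f_x$, that has the following property. For each $x$ there are unions of triangles $B_x$ and $Y_x$ such that
\begin{enumerate}[label=(\roman*)]
\item $f_x=1$ on $B_x\setminus Y_x$, and $f_x=-1$ outside $B_x\cup Y_x$;
\item $\Per B_x\le\ell+\eps$;
\item $Y_x$ is a finite union of squares whose diameters have sum at most $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n=\dim X$. It is enough to obtain (ii) with $(4n+1)\eps$ in place of $\eps$.

We first fix the constants. Choose $\delta>0$ such that $6n\abs{G}\delta\le\eps$ and squares of half-side $2\delta$ embed in $T$. Choose points $z_1,\dots,z_N$ such that the axis-parallel squares of half-side $\delta$ centred at them cover $T$. Write $Q_k(r)$ for the union of the $G$-images of the square of half-side $r$ centred at $z_k$. Take an integer $J>\ell/\eps$. Choose positive numbers $\eta_{-1},\eta_0,\dots,\eta_n$ with
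\[
\eta_j=2^{n+J+2}\,\eta_{j-1},\qquad N\abs{G}\,2^{J+1}\eta_n<\eps\delta .
\]
Subdivide $X$ barycentrically until $\abs{\Omega(x)\sd\Omega(y)}\le\eta_{-1}$ whenever $x$ and $y$ lie in a common simplex.

Next we choose a polygonal set for each simplex $\sigma$. Let $j$ be its dimension and $x_\sigma$ its barycentre. For $t>0$, let $m(t)$ be the infimum of the perimeters of invariant polygonal sets within distance $t$ of $\Omega(x_\sigma)$. This function is non-increasing and takes values in $[0,\ell]$. As $J\eps>\ell$, there is some $t_\sigma\in\{\eta_j,2\eta_j,\dots,2^{J-1}\eta_j\}$ with $m(2t_\sigma)\ge m(t_\sigma)-\eps$. Choose an invariant polygonal set $A_\sigma$ with
\[
\abs{A_\sigma\sd\Omega(x_\sigma)}\le t_\sigma,\qquad \Per A_\sigma\le m(t_\sigma)+\eps\le\ell+\eps .
\]
We arrange that $t_{-\sigma}=t_\sigma$ and $A_{-\sigma}=T\setminus A_\sigma$. The simplex $\sigma$ has fewer than $2^{n+1}$ proper faces $\sigma'$, and each $A_{\sigma'}$ is within $2^{J+1}\eta_{j-1}$ of $\Omega(x_\sigma)$. Therefore
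\begin{equation}\label{eqn:faces}
\Big|\bigcup_{\sigma'<\sigma}A_{\sigma'}\sd\Omega(x_\sigma)\Big|\le\eta_j\le t_\sigma .
\end{equation}
In particular $E_\sigma:=\bigcup_{\sigma'<\sigma}A_{\sigma'}\sd A_\sigma$ has area at most $2^{J+1}\eta_n$.

By the coarea formula,
\[
\int_\delta^{2\delta}\sum_{k=1}^N\abs{\partial Q_k(r)\cap E_\sigma}\,dr\le N\abs{G}\abs{E_\sigma}<\eps\delta .
\]
So the integrand is less than $\eps$ on a set of positive measure. Working in order of increasing dimension, choose $r_\sigma=r_{-\sigma}$ in this set. We require that the edges of the squares in $Q_k(r_\sigma)$ do not overlap the boundary of any $A_{\sigma'}$ with $\sigma'\le\sigma$, or any edge of a square chosen for a proper face. This excludes only finitely many values. Put
\[
R_{\sigma,k}=Q_1(r_\sigma)\cup\dots\cup Q_k(r_\sigma),
\]
so that $R_{\sigma,0}=\emptyset$ and $R_{\sigma,N}=T$. Let $\mathcal T$ be an invariant triangulation in which all of these sets and squares are unions of triangles.

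We define $f_x$ by induction over the skeleta of $X$. Let $\alpha_\sigma$ be the function equal to $1$ on $A_\sigma$ and $-1$ elsewhere. At a vertex $\sigma$ put $f_\sigma=\alpha_\sigma$. If $\dim\sigma\ge1$, a point of $\sigma$ has the form $x=(1-t)y+tx_\sigma$ with $y\in\partial\sigma$ and $t\in[0,1]$. Let $\phi_t$ be the indicator function of $R_{\sigma,k}$ when $t=k/N$, interpolated linearly in $t$ between these values. Set
\[
f_x=(1-\phi_t)f_y+\phi_t\,\alpha_\sigma .
\]
This equals $f_y$ when $t=0$ and $\alpha_\sigma$ when $t=1$. The resulting map is continuous, odd and invariant.

At a vertex take $B_x=A_\sigma$ and $Y_x=\emptyset$. In the inductive step choose $k<N$ with $k\le Nt\le k+1$, write $R=R_{\sigma,k}$, and take
\[
B_x=A_\sigma*_RB_y,\qquad Y_x=Y_y\cup Q_{k+1}(r_\sigma).
\]
Then (i) holds. The set $Y_x$ consists of at most $n\abs{G}$ squares of diameter less than $6\delta$, which gives (iii).

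For (ii), note that on each triangle $B_y$ agrees with some $A_{\sigma'}$, where $\sigma'<\sigma$. By~\eqref{eqn:faces}, the set $B_y*_RA_\sigma$ is within $2t_\sigma$ of $\Omega(x_\sigma)$. Hence
\[
\Per(B_y*_RA_\sigma)\ge m(2t_\sigma)\ge\Per A_\sigma-2\eps .
\]
Moreover $A_\sigma\sd B_y\subset E_\sigma$, and $\abs{\partial R\cap E_\sigma}\le\eps$ by the choice of $r_\sigma$. Substituting into~\eqref{eqn:swap} yields $\Per B_x\le\Per B_y+4\eps$. After at most $n$ steps we have $\Per B_x\le\ell+(4n+1)\eps$.
\end{proof}

\subsection{The Widths}\label{sub:widths}

The final stage is to compare the perimeter of $B_x$ with that of its polygon of periods. This is Crofton's formula once more.

\begin{lem}\label{lem:perimeter}
Let $\ell,\delta>0$. If $\eps$ is sufficiently small, depending only on $\ell$, $\delta$ and $\Lambda$, then for every $f_x$ as in Lemma~\ref{lem:localise} the colouring $c_{f_x}$ is admissible and
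\[
\Per K(c_{f_x})\le\frac{2\ell}{\abs{T}}+\delta .
\]
\end{lem}

\begin{proof}
Write $K=K(c_{f_x})$ and $S=\partial B_x$. Let $\gamma\in\Lambda$ be primitive, with $\eps\abs{\gamma}<\abs{T}$. The closed geodesics of period $\gamma$ that meet $Y_x$ have measure at most $\eps$, and those through a vertex of $\mathcal T$ have measure zero. By~\eqref{eqn:crofton}, one of the remaining geodesics meets $S$ in at most $Z_S(\gamma)/(\abs{T}-\eps\abs{\gamma})$ points. The triangles that it crosses form a closed walk of period $\gamma$, whose cost is this number of points. Therefore
\begin{equation}\label{eqn:support}
2\ip{\kappa}{\gamma}\le\frac{Z_S(\gamma)}{\abs{T}-\eps\abs{\gamma}}\qquad\text{for all }\kappa\in K .
\end{equation}

Applied to a basis of $\Lambda$ and its negative, this shows that for small $\eps$ the set $K$ lies in a disc depending only on $\ell$ and $\Lambda$. In particular $c_{f_x}$ is admissible, and the functions $H_K$ and $Z_S$ have Lipschitz constants independent of $x$ and $\eps$. Now apply~\eqref{eqn:support} to a finite set of primitive vectors whose directions are sufficiently dense in the circle, and then take $\eps$ small. We obtain
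\[
H_K(e^{i\theta})\le\frac{Z_S(e^{i\theta})}{2\abs{T}}+\frac{\delta}{4\pi}\qquad\text{for all }\theta .
\]
By~\eqref{eqn:Z} this integrates to $\Per K\le2(\ell+\eps)/\abs{T}+\delta/2$, which gives the result.
\end{proof}

\begin{thm}\label{thm:widths}
Let $M=\R^2/\Gamma$ be a compact flat orbifold. For every $p\ge1$,
\[
\omega_p(M)=\frac{\abs{M}}{2}\min\left\{\Per P\;\middle|\;P\text{ is a body with }\dim V(P)\ge p+1\right\}.
\]
\end{thm}

\begin{proof}
The right hand side is $\frac12\abs{M}L_p$, and Lemma~\ref{lem:upper} shows that $\omega_p$ is at most this. Suppose that the inequality is strict. Then there is a $p$-sweepout $\Omega:X\to\mathcal C$ and a number $\ell$ with
\[
\Per\Omega(x)\le\ell<\tfrac12\abs{T}L_p\qquad\text{for all }x .
\]
By Lemmas~\ref{lem:localise} and~\ref{lem:perimeter}, there is a continuous odd map $x\mapsto f_x$ from $X$ to $\mathcal F$ such that each body $K(c_{f_x})$ has perimeter less than $L_p$. By the definition of $L_p$, each space $V(K(c_{f_x}))$ has dimension at most $p$.

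Only finitely many such spaces occur, since there are finitely many colourings. A generic linear map $\Pi$ from their sum to $\R^p$ is injective on each of them. By Lemma~\ref{lem:odd}, the map $x\mapsto\Pi F_{f_x}$ is then continuous, odd and nowhere zero. This contradicts Lemma~\ref{lem:BU}.
\end{proof}

\section{Corollaries}\label{sec:cor}

In this last section we first write out Theorem~\ref{thm:widths} for tori and rectangles. We then count lattice points to find the behaviour of the widths for large $p$.

For a torus, $\dim V(P)$ is the number of points of $\Lambda^*$ in $P$. Multiplying $P$ by $\abs{T}$ and rotating it through a right angle gives~\eqref{eqn:torus}. The number of lattice points in a body is odd, so $\omega_{2m-1}=\omega_{2m}$ on every flat torus. The products of cosines in Section~\ref{sec:trig} give unions of closed geodesics whose lengths are the widths.

For the rectangle $[0,a]\times[0,b]$, the group $\Gamma$ is generated by the reflections in the sides. If $P$ is symmetric in both axes, then $V(P)$ is spanned by the functions $\cos(\pi jx/a)\cos(\pi ky/b)$ with $j,k\ge0$ and $(j/2a,k/2b)\in P$. Multiply $P$ by $2ab$. We find that $\omega_p$ is one quarter of the least perimeter of a convex set that is symmetric in both axes and has at least $p+1$ points of $b\Z\times a\Z$ in the closed first quadrant. For the unit square the first values are
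\[
\begin{array}{c||c|c|c|c|c|c|c}
p&1&2&3&4&5&6&7\\ \hline
\omega_p&1&\sqrt2&2&1+\sqrt2&2\sqrt2&1+\sqrt5&2+\sqrt2
\end{array}.
\]
To check these one need only inspect the convex lattice paths from $(0,n)$ to $(m,0)$ with $m^2+n^2\le11$. After rescaling, the first three agree with~\cite{CC}.

For the asymptotics we must know $\dim V(P)$ for a general group. From now on, constants depend only on $M$.

\begin{lem}\label{lem:dimension}
Let $P$ be a body invariant under the point group. Suppose that it contains the disc of radius $r_-$ and lies in the disc of radius $r_+$, both centred at the origin. Then
\[
\frac{\abs{\partial M}}{2}r_--C\le\dim V(P)-\frac{\#(P\cap\Lambda^*)}{\abs{G}}\le\frac{\abs{\partial M}}{2}r_++C .
\]
\end{lem}

\begin{proof}
The dimension of $V(P)$ is the average over $g\in G$ of the trace of $g$ on the complex span of the characters with frequency in $P$. For $g(z)=Az+a$ this trace is the sum of $e^{2\pi i\ip{\kappa}{a}}$ over those $\kappa\in P\cap\Lambda^*$ that are fixed by $A$. The identity contributes $\#(P\cap\Lambda^*)$, and each non-trivial rotation contributes $1$.

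If $A$ is a reflection, its fixed frequencies are the multiples of a primitive vector $\kappa_g$. Since $g^2$ is the translation by $a+Aa\in\Lambda$, we have $2\ip{\kappa_g}{a}\in\Z$. The map $1-A$ sends $T$ onto the circle $\{\ip{\kappa_g}{z}\in\Z\}$, which has length $\abs{T}\abs{\kappa_g}$. It stretches the direction normal to its fibres by a factor of $2$, so by the coarea formula each fibre has length $2/\abs{\kappa_g}$. The fixed set $\Fix g\subset T$ is the fibre over $a$.

There are now two cases. If $\ip{\kappa_g}{a}\notin\Z$, then $\Fix g$ is empty and the trace is $\pm1$. Otherwise $\abs{\Fix g}=2/\abs{\kappa_g}$ and the trace is $1+2\lfloor r_g/\abs{\kappa_g}\rfloor$, where $r_g\in[r_-,r_+]$ is the radius of $P$ in the direction of $\kappa_g$. In both cases the trace is $r_g\abs{\Fix g}+O(1)$. A generic point of a mirror has an orbit of size $\abs{G}/2$, so the lengths $\abs{\Fix g}$ add up to $\frac12\abs{G}\abs{\partial M}$. The lemma follows.
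\end{proof}

The next lemma says that a lattice polygon cannot hold many more frequencies than the disc of the same perimeter. Long edges add lattice points, but they cost area.

\begin{lem}\label{lem:count}
Let $P$ be a body that is a lattice polygon with non-empty interior, invariant under the point group, and with perimeter $2\pi r$. Then
\[
\dim V(P)\le\pi\abs{M}r^2+\tfrac12\abs{\partial M}r+Cr^{2/3}.
\]
\end{lem}

\begin{proof}
Regard the support function $H$ of $P$ as a function of $\theta$. Its mean is $r$, and its maximum satisfies $r_+\le\frac14\Per P=\pi r/2$. The area of $P$ is $\frac12\int(H^2-H'^2)$, and $H-r$ has only harmonics of order at least two. As in Hurwitz's proof of the isoperimetric inequality,
\[
D:=\pi r^2-\operatorname{area}P=\frac12\int\left(H'^2-(H-r)^2\right)\ge\frac38\int H'^2 .
\]
In particular $r_+\le r+C\sqrt D$.

Write the edges of $P$ as $m_jv_j$, where the $m_j$ are positive integers and the $v_j\in\Lambda^*$ are primitive and distinct. At the normal to the $j$-th edge $H'$ jumps upwards by $m_j\abs{v_j}$, so $H'^3/3$ jumps upwards by at least $(m_j\abs{v_j})^3/12$. Between jumps $H''=-H$, so $H'^3/3$ has derivative $-HH'^2$. Going once around the circle gives
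\[
\frac1{12}\sum_jm_j^3\abs{v_j}^3\le r_+\int H'^2,
\qquad\text{and hence}\qquad
D\ge\frac1{16\pi r}\sum_jm_j^3\abs{v_j}^3 .
\]

By Pick's theorem, $\#(P\cap\Lambda^*)=\abs{T}(\pi r^2-D)+\frac12\sum m_j+1$. Combining this with Lemma~\ref{lem:dimension},
\[
\dim V(P)-\pi\abs{M}r^2-\tfrac12\abs{\partial M}r\le\Big(C\sqrt D-\tfrac12\abs{M}D+C\Big)+\sum_j\Big(\frac{m_j}2-\frac{\abs{M}m_j^3\abs{v_j}^3}{32\pi r}\Big).
\]
The first bracket is bounded above by a constant. The $j$-th term of the sum is at most $Cr^{1/2}\abs{v_j}^{-3/2}$, and it is negative unless $\abs{v_j}\le Cr^{1/3}$. The sum of $\abs{v}^{-3/2}$ over the non-zero lattice vectors in this range is at most $Cr^{1/6}$. Since $r$ is bounded below by a positive constant, the right hand side is at most $Cr^{2/3}$.
\end{proof}

For the opposite inequality we use a known estimate in the circle problem. There is an exponent $\vartheta\in(0,2/3)$ such that, for any lattice $\Lambda^*$ of covolume $1/\abs{T}$,
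\begin{equation}\label{eqn:gauss}
\#\{\kappa\in\Lambda^*\mid\abs{\kappa}\le r\}=\pi\abs{T}r^2+O(r^\vartheta)\qquad\text{as }r\to\infty .
\end{equation}
By Huxley's theorem~\cite{Huxley}, applied to an ellipse, any $\vartheta>131/208$ will do.

\begin{thm}\label{thm:weyl}
Let $M$ be a compact flat two-dimensional orbifold. There are constants $0<c<C$ such that for all sufficiently large $p$,
\[
c\,p^{-1/6}\le\sqrt{\pi\abs{M}p}-\frac{\abs{\partial M}}4-\omega_p(M)\le C\,p^{-1/6}.
\]
\end{thm}

\begin{proof}
Let $P_r$ be the convex hull of the points of $\Lambda^*$ in the disc of radius $r$. It has the same space $V$ as that disc. By Lemma~\ref{lem:dimension} and~\eqref{eqn:gauss},
\[
\dim V(P_r)=\pi\abs{M}r^2+\tfrac12\abs{\partial M}r+O(r^\vartheta).
\]
We can therefore achieve $\dim V(P_r)\ge p+1$ with a radius satisfying
\[
\pi\abs{M}r=\sqrt{\pi\abs{M}p}-\tfrac14\abs{\partial M}+O\big(p^{(\vartheta-1)/2}\big).
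\]
The error here is $o(p^{-1/6})$.

We claim that the perimeter of $P_r$ falls short of $2\pi r$ by a multiple of $r^{-1/3}$. Put $\delta=c_0r^{-1/3}$, where $c_0>0$ is small. If $H_{P_r}(e^{i\theta})>r-\delta$, then there is a lattice point in the annulus $r-\delta<\abs{\kappa}\le r$ whose argument is within $2\sqrt{\delta/r}$ of $\theta$. By~\eqref{eqn:gauss}, for large $r$ this annulus contains at most $3\pi\abs{T}c_0r^{2/3}$ lattice points. So the set of such $\theta$ has measure at most $12\pi\abs{T}c_0^{3/2}$, which is less than $\pi$ if $c_0$ is small enough. Hence $\Per P_r\le2\pi r-\pi\delta$. Theorem~\ref{thm:widths} now gives
\[
\omega_p(M)\le\pi\abs{M}r-\tfrac12\pi\abs{M}c_0r^{-1/3},
\]
and this proves the first inequality.

For the second, let $P$ be an invariant lattice polygon attaining $L_p$, and now write $2\pi r$ for its perimeter. Then $\omega_p(M)=\pi\abs{M}r$, and $r=O(\sqrt p)$ by what we have just shown. A segment of this perimeter contains only $O(\sqrt p)$ lattice points, so for large $p$ the polygon has non-empty interior. By Lemma~\ref{lem:count},
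\[
p\le\pi\abs{M}\Big(r+\frac{\abs{\partial M}}{4\pi\abs{M}}\Big)^2+Cp^{1/3}.
\]
Solving for $\pi\abs{M}r$ gives $\omega_p(M)\ge\sqrt{\pi\abs{M}p}-\frac14\abs{\partial M}-Cp^{-1/6}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiex} N.~S. Aiex, \emph{The width of ellipsoids}, Comm. Anal. Geom. 27 (2019), 251--285.

\bibitem{BB} A.~Balog and I.~B\'ar\'any, \emph{On the convex hull of the integer points in a disc}, in Discrete and Computational Geometry, DIMACS Series 6, Amer. Math. Soc., 1991, 39--44.

\bibitem{BL} I.~B\'ar\'any and D.~G. Larman, \emph{The convex hull of the integer points in a large ball}, Math. Ann. 312 (1998), 167--181.

\bibitem{BBH} T.~Beck, S.~Becker-Kahn and B.~Hanin, \emph{Nodal sets of smooth functions with finite vanishing order and $p$-sweepouts}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{CO} E.~Carberry and R.~Ogilvie, \emph{The space of equivariant harmonic tori in the $3$-sphere}, arXiv:2001.09790.

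\bibitem{CC} O.~Chodosh and S.~Cholsaipant, \emph{The $p$-widths of a polygon}, preprint, 2025.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. 137 (2023), 245--342.

\bibitem{CD} M.~Cossarini and P.~Dehornoy, \emph{Intersection norms on surfaces and Birkhoff cross sections}, preprint, 2016.

\bibitem{Gromov} M.~Gromov, \emph{Dimension, nonlinear spectra and width}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

\bibitem{Guth} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009), 1917--1987.

\bibitem{GL} L.~Guth and Y.~Liokumovich, \emph{Parametric inequalities and Weyl law for the volume spectrum}, Geom. Topol. 29 (2025).

\bibitem{Huxley} M.~N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. 87 (2003), 591--609.

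\bibitem{KO} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006), 499--524.

\bibitem{LMN} Y.~Liokumovich, F.~C. Marques and A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018), 933--961.

\bibitem{MN17} F.~C. Marques and A.~Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017), 577--616.

\bibitem{MN21} F.~C. Marques and A.~Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. 378 (2021).

\bibitem{MK} J.~Marx-Kuo, \emph{The $p$-widths of $\R\mathrm{P}^2$}, preprint, 2025.

\bibitem{Schrijver} A.~Schrijver, \emph{Circuits in graphs embedded on the torus}, Discrete Math. 106/107 (1992), 415--433.

\bibitem{Thurston} W.~P. Thurston, \emph{Conway's tiling groups}, Amer. Math. Monthly 97 (1990), 757--773.

\end{thebibliography}

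\end{document}
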